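\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sL}{\mathscr L}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
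\newcommand{\flb}{\bar{\mathfrak l}}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\rH}{\mathrm H}
\newcommand{\rU}{\mathrm U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[On central values of non-self-dual twists]
{On central values of non-self-dual twists for definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F67; Secondary: 11F33, 11G40, 11R23}

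\begin{abstract}
Let $\Pi$ be a cuspidal representation of $\GL(n)$ over an imaginary
quadratic field that comes from a definite unitary group, and let $p$ be an
odd split prime. Under a local hypothesis and a hypothesis on residual Galois
images at ordinary primes, we prove that $L(1/2,\Pi\otimes\chi)\neq0$ for
every Hecke character $\chi$ of sufficiently large critical weight and of
bounded conductor away from $p$, unless $\chi$ is conjugate self-dual. The
ramification at $p$ is arbitrary. This applies to symmetric powers of elliptic
curves of arbitrarily large degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the central values of a fixed automorphic $L$-function
over an imaginary quadratic field $K$, twisted by Hecke characters whose weight
and whose ramification at a prime $p$ both vary. One expects that systematic
vanishing in such a family can only be caused by a sign, and hence only occurs
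among self-dual twists. For elliptic curves and characters of finite order,
this is the analytic form of Mazur's growth number conjecture \cite{Maz84}. We
prove the expectation for twists of large weight of $L$-functions of definite
unitary groups of any rank, under Assumption \ref{as:main}. Once the weight is
large, there is no exceptional non-self-dual character at all.

For Hecke $L$-functions, results of this kind go back to Greenberg
\cite{Gre85} and Rohrlich \cite{Roh84}. For self-dual twists of modular forms,
they are due to Vatsal \cite{Vat02}, Cornut \cite{Cor02} and Hsieh
\cite{Hsi14}. In higher degree, it is already difficult to find one nonzero
twist; see Radziwi{\l}{\l}--Yang \cite{RY} for $\GL(4)$ and Jiang--Zhang
\cite{JZ20} for unitary groups of rank at most $4$. The closest earlier work is
that of Eischen \cite{Eis17} on unitary groups and of
Dimitrov--Januszewski--Raghuram \cite{DJR20} on $\GL(2n)$. There, a $p$-adic
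$L$-function carries the nonvanishing of a non-central critical value to the
center. That argument cannot exclude vanishing along an anticyclotomic line of
central characters, because such a line contains no non-central point.

We treat these lines by changing the prime. An anticyclotomic line for one
prime meets anticyclotomic lines for all other split primes in infinitely many
points. We show that vanishing on one line therefore spreads to all
anticyclotomic twists of odd order ramified at odd split primes. Among these
twists, the method of Mazur--Rubin \cite{MR04,MR18} finds one with trivial
Selmer group. By a theorem of Wan \cite{Wan}, its central value is nonzero.

\subsection{Ray class twists of large weight}

We fix $K\subset\C$ and a positive definite hermitian space $V$ over $K$ of
rank $n\geq2$. Put $G=\rU(V)$. Let $\pi$ be an irreducible automorphic
representation of $G(\A)$ whose base change $\Pi$ to $\GL_n(\A_K)$ is cuspidal.
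For an isomorphism $\iota\colon\C\to\C_r$, let $\bar\rho_\iota$ be the residual
Galois representation attached to $\Pi$.

\begin{definition}
A \emph{character of weight $k$} is a Hecke character $\chi$ of $K$ with
$\chi_\infty(z)=(\bar z/|z|)^k$. It is \emph{critical} if $k\equiv n\bmod2$,
and \emph{self-dual} if $\chi\chi^c=1$. Here $c$ is the complex conjugation.
\end{definition}

\begin{assumption}\label{as:main}
We consider two conditions.
\begin{enumerate}
\item If $G$ is not quasi-split at a prime $v$, then $L(s,\Pi_v\otimes\theta)$
  is finite at $s=-1/2$ for every unitary character $\theta$ of $K_v^\times$.
\item For infinitely many primes $r$ split in $K$, there is
  $\iota\colon\C\to\C_r$ such that $\Pi$ is ordinary above $r$ and
  \[\cG\subset\bar\rho_\iota(G_{K(\mu_r)})\subset\overline\F_r^\times\cdot\cG\]
  for a perfect irreducible subgroup $\cG\subset\GL_n(\overline\F_r)$ that
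  contains a regular unipotent element.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{th:main}
Suppose that Assumption \ref{as:main} holds. Let $p$ be an odd prime split in
$K$, and $\fn$ a nonzero ideal of $O_K$. Then there is $k_0$ such that
\[L(1/2,\Pi\otimes\chi)\neq0\]
for every critical character $\chi$ that is not self-dual, has conductor
dividing $\fn p^\infty$, and has weight $k$ with $|k|\geq k_0$.
\end{theorem}

Nothing is assumed about $\Pi$ at $p$. The primes $r$ are auxiliary.

\begin{corollary}\label{co:sym}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let
$m\geq2$. If $m\equiv1\bmod4$, suppose that $E$ has multiplicative reduction at
some prime that does not split in $K$. Then the conclusion of Theorem
\ref{th:main} holds for the base change of $\Sym^mE$ to $K$, with $n=m+1$.
\end{corollary}

\begin{remark}
The bound $k_0$ is not effective. The theorem says nothing about self-dual
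twists or about small weights. In particular, it does not prove Mazur's
conjecture itself. It depends on the preprint \cite{Wan}, whose result we
recall as Theorem \ref{th:wan}. Both \cite{Wan} and Corollary \ref{co:sym} use
the endoscopic classification of \cite{KMSW}.
\end{remark}

\subsection{Changing the prime}

Fix an integer $k_\pi\equiv n\bmod2$ such that
\begin{equation}\label{eq:tau}
\sigma:=\pi_\infty^\vee\otimes{\det}^{(k_\pi-n)/2}
\end{equation}
is a polynomial representation. A critical character is \emph{dominant} if its
weight is at least $k_\pi$.

\begin{definition}
Let $\ell$ be an odd prime split in $K$, and let $\iota\colon\C\to\C_\ell$ be an
isomorphism, inducing the prime $\fl$ of $K$. Let
$\Gamma_\ell=\Gamma_\ell^+\times\Gamma_\ell^-$ be the Galois group of the
$\Z_\ell^2$-extension of $K$, decomposed under $c$.
\begin{enumerate}
\item The \emph{avatar} of a character $\eta$ of weight $2b$ is the Galois
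  character given on $\A_K^\times$ by
  \[\hat\eta(t)=\iota\bigl(\eta(t)(t_\infty/\bar t_\infty)^b\bigr)\cdot(t_{\flb}/t_{\fl})^b.\]
\item Let $\cY_\iota$ (resp.\ $\cX_\iota$) be the group of characters of even
  weight whose avatar factors through $\Gamma_\ell$ (resp.\ $\Gamma_\ell^-$).
\item Let $\cX$ be the group of Hecke characters of $K$ that are trivial on
  $\A^\times$, trivial on $K_v^\times$ for every nonsplit prime $v$, and
  unramified above $2$.
\end{enumerate}
\end{definition}

We have $\cX_\iota\subset\cX$, because $\Gamma_\ell^-$ is torsion-free, is
inverted by $c$, and is unramified outside $\ell$. The next theorem does not
need Assumption \ref{as:main}.

\begin{theorem}\label{th:switch}
Let $\chi$ be a critical character. Suppose that, for one $\iota$, we have
$L(1/2,\Pi\otimes\chi')=0$ for infinitely many dominant $\chi'\in\chi\cX_\iota$.
Then $L(1/2,\Pi\otimes\chi')=0$ for all dominant $\chi'\in\chi\cX$.
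\end{theorem}

\subsection{Notation and conventions}

\begin{itemize}
\item $\A$ is the ring of ad\`eles of $\Q$, $\psi$ is the standard character of
  $\Q\backslash\A$, and $\epsilon$ is the quadratic character of $K/\Q$.
  We write $[G]=G(\Q)\backslash G(\A)$.
\item $G_F$ is the absolute Galois group of a field $F$. The cyclotomic
  character has Hodge--Tate weight $1$.
\item $L$-functions are taken without archimedean factors. The representation
  $\Pi$ is tempered and its Galois representations are pure at all places
  \cite{Car12}. So local $L$-factors of unitary twists of $\Pi$ or $\Pi^\vee$
  are finite at $1/2$.
\item We fix a $K$-basis of $V$. Once $\iota$ is fixed, we use it to identify
  $\C$ with $\C_\ell$.
\end{itemize}

\section{Interpolation of doubling integrals}

The goal of this chapter is Proposition \ref{pr:measure}, which places the
vanishing central values among the zeros of a power series. We recall the
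doubling method in \S\ref{ss:doubling} and congruences at CM points in
\S\ref{ss:cm}, and build the power series in \S\ref{ss:measure}. The
construction follows Katz \cite{Kat78}, Eischen--Wan \cite{EW16} and
Eischen--Harris--Li--Skinner \cite{EHLS}. We give it in detail because we need
central values for arbitrary $\pi_\ell$. As in the treatment of torus periods
in \cite{LZZ18}, we use vectors supported on units in a Kirillov model, which
requires no condition on $\pi_\ell$. Throughout, $\ell$ and $\iota$ are fixed.

\subsection{The doubling method}\label{ss:doubling}

Let $\VV=V\oplus V$, with the hermitian form negated on the second factor. Put
$H=\rU(\VV)$, and let $i\colon G\times G\to H$ be the inclusion. The isotropic
subspaces $V^\Delta=\{(x,x)\}$ and $V^\nabla=\{(x,-x)\}$ are identified with $V$
by the first coordinate. We write block matrices with respect to
$V^\Delta\oplus V^\nabla$, and put
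\[n(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&1\\1&0\end{pmatrix}=i(1,-1),\qquad
\fc=\frac12\begin{pmatrix}1&1\\1&-1\end{pmatrix}\in\GL_K(\VV).\]
Then $i(h_1,h_2)\fc=\fc\diag(h_1,h_2)$. We identify $H(\Q_\ell)$ with
$\GL(\VV_\fl)$, and write $\fc_\ell$ for $\fc$ viewed in this group.

Let $P=MN$ be the stabilizer of $V^\Delta$, and let $\delta$ be the determinant
of $P$ on $V^\Delta$. The group $N$ consists of the $n(X)$ with $X$
skew-hermitian. Fourier coefficients along $N$ are taken with respect to
$\psi(\tr\beta X)$, for $\beta\in\End_K(V)$ skew-hermitian.

For $\chi$ critical, let $I(\chi)$ be the normalized induction of
$\chi\circ\delta$ to $H(\A)$. As $\chi$ is unitary, the Eisenstein series $E(f)$
is defined for all $f\in I(\chi)$ by analytic continuation. For factorizable
$f$, $\varphi\in\pi$ and $\varphi'\in\pi^\vee$ that are unramified outside $S$,
the doubling identity \cite{PSR87,Li92} reads
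\begin{multline}\label{eq:doubling}
\int_{[G]\times[G]}E(f)(i(h_1,h_2))\varphi(h_1)\varphi'(h_2)\chi(\det h_2)^{-1}\,dh_1dh_2\\
=\frac{L^S(1/2,\Pi\otimes\chi)}{b^S(\chi)}\prod_{v\in S\cup\{\infty\}}
\int_{G(\Q_v)}f_v(i(h,1))\langle\pi_v(h)\varphi_v,\varphi'_v\rangle\,dh.
\end{multline}
Here $b(\chi)=\prod_{j=1}^nL(j,\chi|_{\A^\times}\epsilon^{n-j})$. The character
at $j=1$ is odd, so $b^S(\chi)$ is finite and nonzero.

We take $i(G(\R)\times G(\R))$ as the maximal compact subgroup of $H(\R)$. We
choose the complex structure on the symmetric domain whose holomorphic tangent
space at the base point $z_0$ is
\[\fp^+=\Hom(0\oplus V,V\oplus0)\otimes_K\C=\Ad(\fc)(\Lie N)_\C.\]
Through the trace pairing and $\Ad(\fc)$, a polynomial $Q$ on $\Mat_n(\C)$
defines an element $D_Q\in\Sym\fp^+$, acting by right differentiation. The
representation $\Sym\fp^+$ of $G(\R)\times G(\R)$ is the sum of
$\sigma'\boxtimes\sigma'^\vee$ over the irreducible polynomial representations
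$\sigma'$. The element $D_{\det}$ transforms by $\det\boxtimes\det^{-1}$.

For $\chi$ of weight $k$, let $f_\infty^\circ\in I(\chi)_\infty$ be given by
\[f^\circ_\infty(i(u_1,u_2))=(\det u_1)^{(n-k)/2}(\det u_2)^{-(n+k)/2}.\]
This is the holomorphic section of scalar weight $n$. We use two standard
facts about it.
\begin{itemize}
\item[(A1)] It is killed by $\fp^-$, and $D_Qf_\infty^\circ\neq0$ whenever
  $Q\neq0$ \cite{KV78}.
\item[(A2)] For nondegenerate $\beta$, its Whittaker function vanishes unless
  $\beta$ lies in the positive cone. In that case it equals $q^\beta$ times a
  nonzero constant independent of $\beta$ \cite[\S18]{Shi97}.
\end{itemize}

\subsection{Congruences at CM points}\label{ss:cm}

Fix a compact open subgroup $U^\ell\subset H(\A^{\infty\ell})$. By a \emph{form
of type $\lambda$} we mean a holomorphic automorphic form $f$ on $H(\A)$ that is
invariant under $U^\ell$ and $n(\Mat_n(\Z_\ell))$, and on which
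$G(\R)\times G(\R)$ acts by a character $\lambda$. For
$m\in M(\A^{\infty\ell})$, let $\sum a_\beta(f,m)q^\beta$ be the Fourier
expansion of the holomorphic function attached to $f(\,\cdot\,m)$.

\begin{lem}\label{le:cm}
There are a complete discrete valuation ring $R_0\subset O_{\C_\ell}$ and
nonzero constants $\Omega(\lambda,d)$ with the following property. Let $R$ be
$O_{\C_\ell}$ or the ring of integers of a finite extension of $R_0[1/\ell]$.
Take finitely many forms $f_j$ of types $\lambda_j$ and homogeneous polynomials
$Q_j$. If
\[\sum_jQ_j(\beta)\,a_\beta(f_j,m)\in R\qquad\text{for all $\beta$ and $m$},\]
then
\[\sum_j\Omega(\lambda_j,\deg Q_j)\,(D_{Q_j}f_j)(g\fc_\ell)\in R
\qquad\text{for all $g\in H(\A^{\infty\ell})$}.\]
\end{lem}

\begin{proof}
This is the method of \cite{Kat78}, as extended to $\rU(n,n)$ in \cite{Eis12};
we explain the translation into our notation. A complex point $[z,g]$ gives an
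abelian variety $A_z$ with $\rH_1(A_z,\Q)=\VV$. It lies on the ordinary Igusa
tower when $A_z$ has ordinary reduction and $g_\ell V^\Delta$ is the
multiplicative part of its rational Tate module. The cusps indexed by $m$ are
cusps of the tower, since $V^\Delta$ is their space of vanishing cycles.

Each $f_j$ defines a function on the tower. The $\ell$-adic Maass--Shimura
operator $\theta_Q$ multiplies its $\beta$-th coefficients by $Q(\beta)$
\cite[\S9]{Eis12}. By Hida's irreducibility theorem \cite[\S8.4]{Hid04}, the
components of the tower are separated by $\det\colon H\to\rU(1)$. By Hilbert's
Theorem 90 and weak approximation for $\rU(1)$, the cusps $m$ meet every
component at every finite level. The $q$-expansion principle then shows that
$\sum\theta_{Q_j}f_j$ is a function on the tower defined over $R$.

We have $A_{z_0}=A_1\times A_2$, where $\rH_1(A_1,\Q)=V\oplus0$. The field $K$
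acts on $\Lie A_1$ by its given embedding and on $\Lie A_2$ by the conjugate
one. So both factors are isogenous to powers of a CM elliptic curve, they are
ordinary, and the multiplicative part of $\VV_\fl$ is
$V_\fl\oplus0=\fc V_\fl^\Delta$. Hence $[z_0,g\fc_\ell]$ is a point of the
tower. It is defined over a finite extension $R_0$ of $W(\overline\F_\ell)$,
which is independent of $g$ because $g$ acts by a prime-to-$\ell$ isogeny.

At a CM point, the unit root splitting equals the Hodge splitting, so the
$\ell$-adic and the archimedean operators have the same values
\cite{Kat78,Eis12}. It remains to compare the two trivializations of invariant
differentials. We use the same $\fc$ at $\ell$ and at $\infty$, so on each $A_j$
their ratio commutes with $\End(A_j)$ and is a scalar. These two scalars, and
the normalizations of $q$-expansions and of $D_Q$, give $\Omega(\lambda,d)$.
\end{proof}

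\subsection{Construction of the power series}\label{ss:measure}

\begin{proposition}\label{pr:measure}
Let $\chi_0$ be dominant with $L(1/2,\Pi\otimes\chi_0)\neq0$. There are a
complete discrete valuation ring $R\subset O_{\C_\ell}$ and an element
$\sL\in R[[\Gamma_\ell]]$ such that
\begin{enumerate}
\item $\sL$ does not vanish at the trivial character;
\item if $\eta\in\cY_\iota$, $\chi_0\eta$ is dominant and
  $L(1/2,\Pi\otimes\chi_0\eta)=0$, then $\sL(\hat\eta)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ consist of $2$, $\ell$ and the primes at which $K$, $V$, $\pi$ or
$\chi_0$ is ramified. Choose finite components of $\varphi$ and $\varphi'$,
spherical outside $S$, with $\langle\varphi_v,\varphi'_v\rangle\neq0$. Let
$\chi=\chi_0\eta$ be dominant of weight $k$, where $\eta\in\cY_\iota$ has weight
$2b$. Note that $\eta$ is unramified outside $\ell$. Put $e=(k-k_\pi)/2\geq0$.
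Then $e=e_0+b$, where $e_0$ is the value of $e$ for $\chi_0$.

\emph{Step 1: local sections.} We define $f_\chi=\bigotimes f_v\in I(\chi)$.
Outside $S$, we take the normalized spherical section.

For $v\in S$, the section $f_v$ is supported on $PwN$, with
$f_v(wn(X))=\Phi_v(X)$. Write $F_v(\beta)=\int\Phi_v(X)\psi_v(-\tr\beta X)\,dX$.

For $v\in S\setminus\{\ell\}$, let $F_v$ be the characteristic function of a
large lattice, independent of $\eta$. The map $h\mapsto Pi(h,1)$ is an open
embedding of $G$ in $P\backslash H$ that sends $-1$ to $Pw$. So $f_v(i(h,1))$
is supported on a small compact neighborhood of $-1$. The local integral in
\eqref{eq:doubling} is therefore finite for all $\eta$, and it is nonzero for
$\eta=1$ if the lattice is large enough.

At $\ell$, choose an open subgroup $U_\ell\subset\GL_n(\Z_\ell)$ that fixes
$\varphi_\ell$ and $\varphi'_\ell$, and on whose determinants $\chi_{0,\fl}$ and
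$\chi_{0,\flb}$ are trivial. Put
\[F_\ell(\beta)=\mathbf 1_{U_\ell}(\beta)\,\eta_{\flb}(\det\beta).\]
Then $f_\ell$ is invariant under $n(\Mat_n(\Z_\ell))$. For $u_1,u_2\in U_\ell$,
right translation by $\diag(u_1,u_2)$ replaces $F_\ell(\beta)$ by
\begin{equation}\label{eq:equivariance}
\chi_{\flb}(\det u_1)^{-1}\chi_\fl(\det u_2)F_\ell(u_2^{-1}\beta u_1)
=(\chi_\fl\chi_{\flb}^{-1})(\det u_2)\,F_\ell(\beta).
\end{equation}
We will use the right translate of $f_\ell$ by $\fc_\ell$. The Bruhat
decomposition of $\fc\diag(h,1)$ gives, up to a nonzero constant,
\[f_\ell(i(h,1)\fc_\ell)=\chi_{\flb}(\det h)^{-1}|\det h|^{-n/2}\,\Phi_\ell(-h^{-1}).\]
So the local integral is a Godement--Jacquet integral for
$\pi_\ell^\vee\otimes\chi_{\flb}$ at $1/2$, and is finite. For $\eta=1$, the
dual integral in the functional equation \cite{GJ72} is a nonzero multiple of
$\langle\varphi_\ell,\varphi'_\ell\rangle$. The $\gamma$-factor is finite at
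$1/2$, so the local integral is nonzero.

At $\infty$, we take $f_\infty^\circ$. Let $\cP$ be the space of polynomials of
type $\sigma\boxtimes\sigma^\vee$, which are all homogeneous of one degree, and
fix a nonzero $Q\in\cP$. We will use $D_{Q\det^e}f_\infty^\circ$. By (A1) and
\eqref{eq:tau}, its restriction to $i(G(\R),1)$ is a nonzero sum of matrix
coefficients of $\pi_\infty^\vee$. We choose $\varphi_\infty$ and
$\varphi'_\infty$ so that the local integral is nonzero for $\eta=1$.

\emph{Step 2: Fourier coefficients.} The series $E(f_\chi)$ is a form in the
sense of \S\ref{ss:cm}, for a level $U^\ell$ independent of $\eta$. If
$F_\ell(\beta)=0$, then $f_\ell$ is killed by averaging against
$\psi_\ell(-\tr\beta X)$ over a large compact subgroup of $N(\Q_\ell)$. So the
coefficient at $(\beta,m)$ vanishes unless $\beta\in U_\ell$. In particular,
only nondegenerate $\beta$ occur, and their coefficients are products of local
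Whittaker integrals $W_{\beta,v}$.

Put $\tilde\chi=\chi|\cdot|_K^{n/2}$, an algebraic Hecke character. For
$v\neq\ell$, we have
\[W_{\beta,v}(m_v)=\tilde\chi_v(\delta(m_v)^c)^{-1}\,|\delta(m_v)|_K^n\,W_{\beta',v}(1),\]
where $\beta'$ is the translate of $\beta$ by $m_v$. For $v\in S\setminus\{\ell\}$,
the last factor is $F_v(\beta')\in\{0,1\}$. For $v\notin S$, the product
$b_v(\chi)W_{\beta',v}(1)$ is a polynomial in $\tilde\chi_v(v)$ with integer
coefficients independent of $\chi$, equal to $1$ for almost all $v$
\cite[Theorem 13.6, Proposition 19.2]{Shi97}. By (A2), a nonzero multiple
$E_\chi$ of $E(f_\chi)$ therefore satisfies
\[a_\beta(E_\chi,m)=F_\ell(\beta)\sum_jn_j\tilde\chi(t_j).\]
Here the sum is finite, and $n_j\in\Z_{(\ell)}$ and
$t_j\in\A_K^{\infty\ell,\times}$ depend only on $(\beta,m)$.

For $x\in\Z_\ell^\times$, the number $x^b\eta_{\flb}(x)$ is the value of
$\hat\eta$ at the id\`ele $x$ placed at $\flb$. Let $R$ be a finite extension of
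$R_0$ containing $\tilde\chi_0(\A_K^{\infty\ell,\times})$. It follows that for
each monomial $Q'$ and each $(\beta,m)$, there is $\mu\in R[\Gamma_\ell]$,
independent of $\eta$, with
\begin{equation}\label{eq:coefficient}
Q'(\beta)(\det\beta)^e\,a_\beta(E_\chi,m)=\hat\eta(\mu).
\end{equation}

\emph{Step 3: measures.} Fix $g\in H(\A^{\infty\ell})$ and a monomial $Q'$ of
the same degree as $Q$. Consider the assignment
\begin{equation}\label{eq:assignment}
\hat\eta\longmapsto\Omega_\eta\cdot(D_{Q'\det^e}E_\chi)(g\fc_\ell),
\end{equation}
where $\Omega_\eta$ is the constant of Lemma \ref{le:cm}; it is independent of
$Q'$ and $g$. Suppose that a linear combination of the functions $\hat\eta$
takes values in $O_{\C_\ell}$, or in $R$. By \eqref{eq:coefficient} and Lemma
\ref{le:cm}, the same combination of their images lies in the same ring. The
functions $\hat\eta$ include all characters of finite order. So
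\eqref{eq:assignment} is integration against an element of $R[[\Gamma_\ell]]$.

\emph{Step 4: the global integral.} Put
\[Z(\eta)=\int_{[G]\times[G]}(D_{Q\det^e}E_\chi)(i(h_1,h_2)\fc_\ell)\,
\chi(\det h_2)^{-1}\varphi(h_1)\varphi'(h_2)\,dh_1dh_2.\]
By \eqref{eq:doubling} and Step 1, we have $Z(1)\neq0$, and $Z(\eta)=0$ whenever
$L(1/2,\Pi\otimes\chi)=0$.

By \eqref{eq:equivariance}, the integrand is invariant under a compact open
subgroup of $G(\A^\infty)^2$ independent of $\eta$. Translating its first two
factors by $(u_1,u_2)\in G(\R)^2$ has the effect of replacing $Q$ by
\[(\det u_1/\det u_2)^{(n-k_\pi)/2}\Ad(i(u_1,u_2))Q\in\cP,\]
which is also independent of $\eta$. By weak approximation, the finitely many
double cosets have representatives in $G(\A^{\infty\ell})^2$. Thus $Z(\eta)$ is
a finite linear combination, with coefficients independent of $\eta$, of terms
\[\hat\eta(\det h_2)^{-1}(D_{Q'\det^e}E_\chi)(i(h_1,h_2)\fc_\ell),
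\qquad h_1,h_2\in G(\A^{\infty\ell}).\]
By Step 3, we get $\Omega_\eta Z(\eta)=\sum_jc_j\sL_j(\hat\eta)$ with
$c_j\in\C_\ell$ and $\sL_j\in R[[\Gamma_\ell]]$.

After a finite extension of $R$, we may assume that the $c_j$ are linearly
independent over the algebraic closure of $R[1/\ell]$ in $\C_\ell$. The values
$\sL_j(\hat\eta)$ lie in that closure, so $Z(\eta)=0$ forces all of them to
vanish. We take for $\sL$ one of the $\sL_j$ that is nonzero at the trivial
character.
\end{proof}

\section{Anticyclotomic lines at different primes}

In this chapter, we show that the groups $\cX_\iota$ generate $\cX$, and deduce
Theorem \ref{th:switch}.

\subsection{Generation}

The group $(1+\ell O_{K,\ell})/(1+\ell\Z_\ell)$ embeds in $\Gamma_\ell^-$ with
finite index. Extending its character $t\mapsto t_{\flb}/t_\fl$ to
$\Gamma_\ell^-$, we obtain an element $\nu_\iota\in\cX_\iota$ of weight $2$.

\begin{lem}\label{le:generation}
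The groups $\cX_\iota$, for all odd split primes $\ell$ and all $\iota$, generate
$\cX$.
\end{lem}

\begin{proof}
All these groups consist of characters of the compact group
$\A_K^\times/K^\times\A^\times$. By Pontryagin duality, it suffices to show that
an id\`ele $t$ killed by every $\cX_\iota$ is killed by $\cX$.

The characters of finite order show that $t$ has trivial image in every
$\Gamma_\ell^-$. So $\hat\nu_\iota(t)=1$. As also $\nu_\iota(t)=1$, we get
\begin{equation}\label{eq:t}
\iota(t_\infty/\bar t_\infty)=t_\fl/t_{\flb}.
\end{equation}
Composing $\iota$ with an element of $\Aut(\C/K)$ does not change $\fl$. Hence
$t_\infty/\bar t_\infty$ is fixed by $\Aut(\C/K)$, so it is an element of $K$ of
norm one. By Hilbert's Theorem 90, we may multiply $t$ by an element of
$K^\times$ so that $t_\infty$ is real. Then \eqref{eq:t} gives $t_\fl=t_{\flb}$
for every odd split $\ell$.

After multiplying by an element of $\A^\times$, we may assume that $t$ is
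supported above $2$ and the nonsplit primes. The nonsplit part is killed by
$\cX$. This finishes the proof unless $2=\fq\bar\fq$ splits. In that case, we may
assume that $t=\varpi_\fq^j$ for a uniformizer $\varpi_\fq$. Write
$\fq^h=(\alpha)$. Then $\nu_\iota(\varpi_\fq)^h$ is $\alpha/\bar\alpha$ times a
root of unity, so it has infinite order. Therefore $j=0$.
\end{proof}

\subsection{Propagation of vanishing}

\begin{proof}[Proof of Theorem \ref{th:switch}]
Let $Z$ be the set of dominant $\chi'$ with $L(1/2,\Pi\otimes\chi')=0$. We first
note the following.
\begin{itemize}
\item[$(*)$] If a coset of $\cX_\iota$ meets $Z$ in an infinite set, then all its
  dominant members lie in $Z$.
\end{itemize}
Otherwise, apply Proposition \ref{pr:measure} to a dominant member outside $Z$.
The image of $\sL$ in $R[[\Gamma_\ell^-]]\simeq R[[T]]$ would be nonzero with
infinitely many zeros, contrary to Weierstrass preparation.

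Fix $\nu\in\cX$ of positive weight. For every $\iota$, its avatar factors
through an extension of $\Gamma_\ell^-$ by a finite group. So some positive
power of $\nu$ lies in $\cX_\iota$. Call a critical character $\chi'$
\emph{degenerate} if there is $d\geq1$ such that $\chi'\nu^{dj}\in Z$ for all
large $j$.

If $\chi'$ is degenerate, then $\chi'\cX_\iota$ meets $Z$ in an infinite set,
for every $\iota$. Conversely, if a coset of $\cX_\iota$ meets $Z$ in an infinite
set, then by $(*)$ all its members are degenerate. So the set of degenerate
characters is stable under every $\cX_\iota$, and hence under $\cX$ by Lemma
\ref{le:generation}. It contains $\chi$ by hypothesis, and its dominant members
lie in $Z$ by $(*)$.
\end{proof}

\section{Twists with trivial Selmer group}

This chapter proves the following proposition, which rules out the conclusion
of Theorem \ref{th:switch} for non-self-dual $\chi$. We recall Wan's theorem in
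\S\ref{ss:wan}, prepare the residual representation in \S\ref{ss:auxiliary},
and lower its Selmer group in \S\ref{ss:lowering}.

\begin{proposition}\label{pr:existence}
Suppose that Assumption \ref{as:main} holds. If $\chi$ is critical and not
self-dual, then $L(1/2,\Pi\otimes\chi')\neq0$ for some dominant
$\chi'\in\chi\cX$.
\end{proposition}

\subsection{A theorem of Wan}\label{ss:wan}

Let $r$ be an odd split prime, and fix an isomorphism $\C\to\C_r$. For $\chi$
critical, let $\cV_\chi$ be the $r$-adic representation of $G_K$ with
\[L(\cV_\chi^\vee(1),s)=L(s+1/2,\Pi\otimes\chi).\]
It is pure of weight $-1$. Put $\xi=\chi\chi^c$. This character has finite order
and depends only on $\chi\cX$. Since $\Pi^c\simeq\Pi^\vee$, we have
\begin{equation}\label{eq:conjugate}
\cV_\chi^c\simeq\cV_\chi^\vee(1)\otimes\xi^{-1}.
\end{equation}
We say that $\chi$ is \emph{very dominant} if it is dominant, and the Hodge--Tate
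weights of $\cV_\chi$ are all $\geq2$ at one prime $\fr$ above $r$ and all
$\leq-2$ at $\bar\fr$. This holds once the weight of $\chi$ exceeds a bound
independent of $r$. The Bloch--Kato condition at $\bar\fr$ is then zero.

The following is the case of signature $(n,0)$ of \cite[Theorem 1.3]{Wan}, which
extends a result of Skinner--Urban \cite{SU06} to non-self-dual twists.

\begin{theorem}[Wan]\label{th:wan}
Suppose that Assumption \ref{as:main} (1) holds, that $\pi$ is unramified and
ordinary above $r$, and that the residual representation of $\Pi$ is absolutely
irreducible. Let $\chi$ be very dominant and unramified above $r$. If
$L(1/2,\Pi\otimes\chi)=0$, then $\rH^1_f(K,\cV_\chi)\neq0$.
\end{theorem}

\subsection{Auxiliary characters}\label{ss:auxiliary}

\begin{lem}\label{le:character}
Let $d\geq1$. Let $\Sigma$ be a finite $c$-stable set of primes of $K$ that
contains those above $2d$ and generates the class group. Let $\fq\notin\Sigma$
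be a prime with $\fq\neq\bar\fq$ that splits completely in
$K(\mu_d,(O_{K,\Sigma}^\times)^{1/d})$. Then there is $\nu\in\cX$ of order $d$
that is totally ramified at $\fq$ and $\bar\fq$, unramified elsewhere, and
trivial on $K_v^\times$ for all $v\in\Sigma$.
\end{lem}

\begin{proof}
The ray class group modulo $\fq$, divided by the classes of $\Sigma$, is
$(O_K/\fq)^\times/O_{K,\Sigma}^\times$. By the splitting condition, it has a
character $\mu$ of order $d$. Put $\nu=\mu/\mu^c$. At a nonsplit prime $\mu$ is
unramified, so it is locally equal to $\mu^c$.
\end{proof}

We begin the proof of Proposition \ref{pr:existence}. After twisting by $\cX$,
we may assume that $\chi$ is very dominant. Choose a prime $r\geq5$ as in
Assumption \ref{as:main} (2), so large that
\begin{itemize}
\item $\pi$, $\chi$ and the field of Frobenius traces of $\cV_\chi$ are unramified
  above $r$;
\item $r$ does not divide the order of $\xi$;
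\item the Hodge--Tate weights of $\cV_\chi$ have absolute value at most $r-3$.
\end{itemize}
The residual representation is absolutely irreducible, so $\cV_\chi$ has a
stable lattice over an unramified extension $O_0$ of $\Z_r$. Let $\F$ be the
residue field and $B$ the residual representation. Put $B^*=B^\vee(1)$. We
replace $\cG$ by its dual, and enlarge $O_0$ so that it contains the values of
$\xi$ and so that $G_{K(\mu_r)}$ acts on $B$ through $\F^\times\cdot\cG$.

By ordinarity, inertia above $r$ acts on the semisimplification of $B$ by
powers $\omega^j$ of the cyclotomic character, with $2\leq|j|\leq r-3$. Hence
\begin{equation}\label{eq:local}
\rH^0(K_v,B)=\rH^2(K_v,B)=0\qquad\text{for $v\mid r$}.
\end{equation}

Apply Lemma \ref{le:character} with $d=|\F^\times|$, with $\Sigma$ containing the
primes above $r$ and all ramified primes, and with a prime $\fq_0$ given by
Chebotarev's theorem. Twist $\chi$ by the resulting character. Everything above
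remains true. In addition, inertia at $\fq_0$ now acts on $B$ through the full
group of scalars $\F^\times$, while $\xi$ and $\omega$ are unramified there.

Let $L/K$ be the splitting field of $B$, $\xi$ and $\mu_r$.

\begin{lem}\label{le:tau}
The group $\Gal(L/K(\mu_r))$ has no quotient of order $r$. It contains
\begin{enumerate}
\item an element that is central in $\Gal(L/K)$ and acts on $B$ by a scalar
  different from $1$;
\item an element $\tau$ that is regular unipotent on $B$ and satisfies
  $\xi(\tau)\neq1$.
\end{enumerate}
\end{lem}

\begin{proof}
The group embeds in $(\F^\times\cdot\cG)\times\F^\times$. Its commutator subgroup
is $\cG\times1$, which has index prime to $r$. This proves the first claim.
Inertia at $\fq_0$ gives (1).

The character $\xi$ is nontrivial and unramified above $r$, so it is nontrivial
on $G_{K(\mu_r)}$. Take an element on which $\xi\neq1$. Multiplying by a
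commutator, we make it act on $B$ as a scalar times a regular unipotent
element. We remove the scalar using inertia at $\fq_0$.
\end{proof}

\subsection{Lowering the Selmer group}\label{ss:lowering}

Put $O=O_0[\zeta_r]$, with uniformizer $\varpi=\zeta_r-1$. From now on, we twist
$\chi$ only by characters in $\cX$ of order $r$ that are unramified above $r$.
This does not change $B$ or $L$. Let $T_\chi$ be the stable $O$-lattice in
$\cV_\chi$, so that $T_\chi/\varpi=B$. Define $\Sel(\chi)\subset\rH^1(K,B)$ by
the local conditions
\[\Lambda_\fr=\rH^1(K_\fr,B),\qquad\Lambda_{\bar\fr}=0,\qquad
\Lambda_v=\text{image of }\rH^1(K_v,T_\chi)\quad(v\nmid r).\]
Let $\Sel^*(\chi)\subset\rH^1(K,B^*)$ be the dual Selmer group.

For $v\nmid r$, purity gives $\rH^j(K_v,\cV_\chi)=0$ for all $j$. So
\begin{equation}\label{eq:boundary}
\rH^1(K_v,T_\chi)\simeq\rH^0(K_v,\cV_\chi/T_\chi)
\end{equation}
is finite, and $\dim\Lambda_v=\dim\rH^0(K_v,B)$. If $T_\chi$ is unramified at $v$,
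then $\Lambda_v$ is the unramified subspace. In the Greenberg--Wiles formula,
$\fr$ contributes $n$ by \eqref{eq:local}, the complex place contributes $-n$,
and all other terms vanish. Therefore
\begin{equation}\label{eq:balanced}
\dim\Sel(\chi)=\dim\Sel^*(\chi).
\end{equation}

\begin{lem}\label{le:lowering}
If $\Sel(\chi)\neq0$, then $\dim\Sel(\chi\nu)<\dim\Sel(\chi)$ for some
$\nu\in\cX$ of order $r$ that is unramified above $r$.
\end{lem}

\begin{proof}
By \eqref{eq:balanced}, we can choose nonzero classes $x\in\Sel(\chi)$ and
$y\in\Sel^*(\chi)$. Take $\Sigma$ as in Lemma \ref{le:character} for $d=r$,
containing all primes at which $K$, $\Pi$ or $\chi$ is ramified. Put
$K'=K(\mu_r,(O_{K,\Sigma}^\times)^{1/r})$ and $L'=LK'$.

By Lemma \ref{le:tau}, the fields $L$ and $K'$ are linearly disjoint over
$K(\mu_r)$. So both elements of that lemma extend to $L'$, acting trivially on
$K'$. The first is then central in $\Gal(L'/K)$. Hence
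$\rH^1(L'/K,B)=\rH^1(L'/K,B^*)=0$, and $x$ and $y$ restrict to nonzero
homomorphisms on $G_{L'}$. By irreducibility, their images span $B$ and $B^*$.

Lift $\tau$ to $G_K$. The set of $\gamma\in G_{L'}$ with
$x(\tau\gamma)\in(\tau-1)B$ is empty or a coset of a subgroup of index at least
$r$. The same holds for $y$. Two such sets cannot cover $G_{L'}$. By
Chebotarev's theorem, there is a prime $\fq\notin\Sigma$ with $\fq\neq\bar\fq$,
whose Frobenius on $L'$ is $\tau$, and such that $x_\fq\neq0$ and $y_\fq\neq0$.
Let $\nu$ be the character of order $r$ given by Lemma \ref{le:character}.

We compare the local conditions for $\chi$ and $\chi\nu$. They agree on $\Sigma$,
where $\nu$ is trivial. They agree outside $\Sigma\cup\{\fq,\bar\fq\}$, where both
are unramified. By \eqref{eq:conjugate}, all eigenvalues of Frobenius at
$\bar\fq$ on $B$ equal $\xi(\tau)^{-1}$, which differs from $1$ in $\F$. As the
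norm of $\fq$ is $1$ modulo $r$, we get $\rH^1(K_{\bar\fq},B)=0$.

It remains to consider $\fq$. Since $\tau$ is regular unipotent,
$\rH^1(K_\fq,B)$ is a plane, and the condition for $\chi$ is its unramified
line. Some inertia element at $\fq$ acts on $T_{\chi\nu}$ by $\zeta_r$. So the
right-hand side of \eqref{eq:boundary} for $\chi\nu$ is the line $B^{\tau=1}$.
If $a\in T_{\chi\nu}$ lifts a generator, the new condition is spanned by the
cocycle $g\mapsto(g-1)a/\varpi$ modulo $\varpi$. This cocycle is nonzero on
inertia, so the new condition meets the unramified line trivially.

Let $x'\in\Sel(\chi\nu)$. By global reciprocity, $x'_\fq$ is orthogonal to
$y_\fq$, which spans the unramified line for $B^*$. So $x'_\fq$ is unramified,
and hence zero. Thus $\Sel(\chi\nu)$ is a subspace of $\Sel(\chi)$ that does not
contain $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:existence}]
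By Lemma \ref{le:lowering}, we reach a very dominant $\chi'\in\chi\cX$,
unramified above $r$, with $\Sel(\chi')=0$. By Theorem \ref{th:wan}, it suffices
to show that $\rH^1_f(K,\cV_{\chi'})=0$.

A nonzero class could be scaled to an element $z\in\rH^1(K,T_{\chi'})$ not
divisible by $\varpi$. The localization of $z$ at $\bar\fr$ is torsion, and hence
zero by \eqref{eq:local}. The reduction of $z$ would then be a nonzero element
of $\Sel(\chi')$.
\end{proof}

\section{Proof of main theorems}

We pass from anticyclotomic lines to all ray class characters in
\S\ref{ss:zeros}, and finish the proofs in \S\ref{ss:conclusion}.

\subsection{Zeros in two variables}\label{ss:zeros}

The next lemma is in the spirit of Monsky \cite{Mon81}. Write
$\Gamma=\Gamma_p$, and let $R\subset O_{\C_p}$ be a complete discrete valuation
ring.

\begin{lem}\label{le:zeros}
Let $\sL\in R[[\Gamma]]$ be nonzero. Let $u\colon\Gamma\to R^\times$ be a
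continuous character of infinite order that is trivial on $\Gamma^+$. Suppose
that $\sL(u^{b_j}\zeta_j)=0$ for distinct integers $b_1,b_2,\dots$ and characters
$\zeta_j$ of finite order. Then infinitely many $\zeta_j$ have the same
restriction to $\Gamma^+$.
\end{lem}

\begin{proof}
We pass to subsequences freely. The claim is clear if the orders of the
$\zeta_j$ are bounded, so assume that they tend to infinity. Assume also that
$b_j\to s$ in $\Z_p$.

The kernel of $\zeta_j$ contains an element outside $\Gamma^p$. We may assume
that these elements converge to some $\gamma_2$, which we complete to a basis
$\gamma_1,\gamma_2$ of $\Gamma$. Then the order of $\zeta_j(\gamma_1)$, divided by
the order of $\zeta_j(\gamma_2)$, tends to infinity. Put $X=\gamma_1-1$. We use
a subscript $j$ for values at $u^{b_j}\zeta_j$. Then $\val(X_j)\to0$.

Suppose that the order of $\zeta_j(\gamma_2)$ tends to infinity. With
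$Y=\gamma_2-1$, we have $\val(Y_j)\to0$ and $\val(Y_j)/\val(X_j)\to\infty$. Divide
$\sL$ by a power of the uniformizer so that its reduction is nonzero. Among the
monomials of the reduction with least degree in $Y$, take the one with least
degree in $X$. For large $j$, this monomial strictly dominates all other terms
of $\sL(X_j,Y_j)$, which is a contradiction.

So we may assume that $\zeta_j(\gamma_2)=\zeta$ is constant, and that $\zeta\in R$.
Now put $Y=\gamma_2-\zeta u(\gamma_2)^s$, so that $Y_j\to0$. Write $\sL=Y^a\sL'$
with $\sL'(X,0)\neq0$. By Weierstrass preparation, $\val\sL'(X_j,0)$ is bounded
for large $j$. Hence $\sL'(X_j,Y_j)\neq0$, and so $Y_j=0$, for large $j$. As the
$b_j$ are distinct, $u(\gamma_2)$ is a root of unity. Therefore $\gamma_2$ lies in
$\Gamma^+$ and generates it, and the lemma follows.
\end{proof}

\subsection{Conclusion}\label{ss:conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
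We have $L(s,\Pi\otimes\chi)=L(s,\Pi^\vee\otimes\chi^c)$, and Assumption
\ref{as:main} also holds for $\pi^\vee$. So it suffices to treat positive
weights. Fix $\iota\colon\C\to\C_p$. Theorem \ref{th:switch} and Proposition
\ref{pr:existence} give the following.
\begin{itemize}
\item[$(**)$] If $\chi$ is critical and not self-dual, then
  $L(1/2,\Pi\otimes\chi')=0$ for only finitely many dominant
  $\chi'\in\chi\cX_\iota$.
\end{itemize}

The ray class group modulo $\fn p^\infty$ is an extension of $\Gamma_p$ by a
finite group. So the critical characters of conductor dividing $\fn p^\infty$
form finitely many cosets of $\cY_\iota$. Consider one of them. It has a member
that is not self-dual, since twisting by a character $\theta$ of $\Gamma_p^+$
multiplies $\chi\chi^c$ by $\theta^2$. By $(**)$, it has a dominant member
$\chi_0$ with nonzero central value. Let $\sL$ be given by Proposition
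\ref{pr:measure}, and enlarge $R$ to contain the values of $u=\hat\nu_\iota$.

Every member of the coset has the form $\chi_0\nu_\iota^b\zeta$, with $b\in\Z$ and
$\zeta$ a character of $\Gamma_p$ of finite order. Suppose that the central value
vanishes for non-self-dual members of arbitrarily large weight. They give zeros
of $\sL$ as in Lemma \ref{le:zeros}. So infinitely many of them lie in one coset
of $\cX_\iota$, which contradicts $(**)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:sym}]
By Newton--Thorne \cite{NT21}, $\Sym^mE$ is automorphic. Its base change $\Pi$ to
$K$ is regular algebraic and conjugate self-dual. It is cuspidal because $E$ has
no complex multiplication.

If $n\not\equiv2\bmod4$, choose $V$ so that $G$ is quasi-split at all primes.
Otherwise, choose $V$ so that $G$ fails to be quasi-split exactly at the given
prime $v$ of multiplicative reduction. In that case, $\Pi_v$ is a twist of the
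Steinberg representation, so the poles of $L(s,\Pi_v\otimes\theta)$ have real
part $-m/2\neq-1/2$. In both cases, $\Pi$ descends to $G$ by
\cite[Theorem 1.7.1]{KMSW}, and Assumption \ref{as:main} (1) holds.

The ordinary primes of $E$ have density one, and for large $r$ the image of
$G_{K(\mu_r)}$ on $E[r]$ is $\SL_2(\F_r)$ \cite{Ser68,Ser72}. For $r>\max(3,m)$,
the group $\cG=\Sym^m\SL_2(\F_r)$ is perfect and irreducible, and it contains a
regular unipotent element. So Assumption \ref{as:main} (2) holds as well.
\end{proof}

\end{document}
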